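# Schur dynamics and stacks of directed landscapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the scaling limit of the Schur dynamics, jointly in space, time and the row index, at the frozen boundary and on surfaces with sparse steps. The limit is a Markov process built from a sequence of independent directed landscapes, with each row reflected off the preceding one. It does not depend on the microscopic rule used when two rows meet.

At the frozen boundary we allow general initial data, and we obtain a max–min formula for the whole Airy line ensemble. For sparse steps we obtain a continuum growth model in 2+1 dimensions. We compute its speed, which is of anisotropic KPZ type, and show that the $t^{1/3}$ fluctuations of a single row are reduced to $O(\log t)$.

**Contents**

Introduction

1. The directed landscape
2. The Schur dynamics and contact growth
3. Example. Push-block particles and domino shuffling
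4. Stacks of landscapes and the edge limit
5. Two-sided stacks and the vicinal limit
6. General properties of stacks
7. General limits of contact growth
8. Application to the edge
9. Application to the two-sided stacks

## Introduction

Borodin [B] constructed Markov chains that preserve the Schur processes of [OR], and proposed them as a setting for large time asymptotics with general initial data. Members of this family, and their limits, include the growth model of Borodin and Ferrari [BF] and domino shuffling.

Three parts of the large time picture are relevant here. Along space-like paths the dynamics is determinantal, and its edge converges to the Airy line ensemble [PS2], [J2], [DNV]. The first row alone is a last passage percolation, so it converges to the KPZ fixed point [MQR] and is governed by the directed landscape [DOV], [DV]. In the bulk, at a fixed slope, the surface belongs to the anisotropic KPZ class and has logarithmic fluctuations [BF], [T], cf. [PS1], [L]. None of these results describes the joint evolution of the rows in time-like directions. To our knowledge, no multi-time edge limit was available even for the second row.

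This paper gives the full limit when neighbouring rows are a distance of order $N^{1/3}$ apart and time is of order $N$. There are two regimes.

The first is the edge. All rows converge jointly to an explicit Markov process, which we call a *stack of landscapes* (Theorem 6). It follows that the Airy line ensemble is a max–min functional of independent directed landscapes (Corollary 7). The known description of this ensemble by disjoint paths in a single landscape [DZ] leads to a different evolution (Proposition 8).

The second is a *vicinal* surface, made of a doubly infinite family of rows. Here there is no top row from which to start, and reflection acts instantaneously. We show that distant rows are nevertheless screened off, so that the two-sided stack exists and is the limit of the dynamics (Theorems 9 and 10). At unit spacing it descends with speed exactly $\pi^2/3$, up to an error $O(\log t)$ (Theorem 11). Thus a single process connects the one-dimensional KPZ class with the two-dimensional anisotropic one.

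The stack is a KPZ counterpart of Warren's interlaced Brownian motions [W], whose universality was proved in [GS]. Its definition combines Skorokhod reflection with optimization over paths. KPZ interfaces near a wall have been studied in physics, see [MH]. We use the upper and lower relaxed limits of Barles and Perthame [BP], and a chaining argument of the kind found in [BSS], [DV]. Convergence of a single free row is taken from [DV]. We treat only homogeneous parameters and the diagonal direction.

## 1. The directed landscape

Points of the plane are written $p=(x_p,t_p)$. The directed landscape is a random continuous function $\mathcal L(o;p)$ of pairs with $t_o<t_p$. Put
$$E(o;p)=\frac{(x_p-x_o)^2}{t_p-t_o},\qquad \mathcal L(p;p)=E(p;p)=0.$$

We use the following facts from [DOV]. The landscape satisfies $\mathcal L(o;p)\ge\mathcal L(o;z)+\mathcal L(z;p)$ and is independent on disjoint time intervals. The law of $\mathcal L+E$ is invariant under translations, shears, and the scaling of height, space and time by $a,a^2,a^3$.

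A *path* is a continuous function $\gamma:[s,t]\to\mathbb R$, and we write $\gamma_r=(\gamma(r),r)$. Its *length* $\mathcal L(\gamma)$ is the infimum of $\sum_i\mathcal L(\gamma_{r_i};\gamma_{r_{i+1}})$ over partitions of $[s,t]$. Length is additive under concatenation. Almost surely any two points $o,p$ with $t_o<t_p$ are joined by a *geodesic*, that is, a path of length $\mathcal L(o;p)$.

Let $\mathcal L_k$, $k\in\mathbb Z$, be independent landscapes. By [DOV, Corollary 10.7] and a union bound over $k$, for each $\varepsilon>0$ there is a finite random $\Lambda_\varepsilon$ such that
$$|\mathcal L_k(o;p)+E(o;p)|\le\Lambda_\varepsilon\,T\,(2+|k|+|x_o|+|x_p|)^\varepsilon\,(t_p-t_o)^{1/4}\tag{1}$$
for all $k$, all $T\ge1$ and all $0\le t_o<t_p\le T$.

If $\gamma$ has finite length, then $r\mapsto\mathcal L(\gamma|_{[r,t]})$ is continuous. Indeed, this function and $r\mapsto\mathcal L(\gamma|_{[s,r]})$ are both upper semicontinuous, and their sum is constant.

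We denote the parabolic Airy line ensemble by $\mathcal A_1>\mathcal A_2>\cdots$. It has the Brownian Gibbs property [CH], and for each $x$ the points $\mathcal A_k(x)+x^2$ form the Airy point process.

## 2. The Schur dynamics and contact growth

For a site $v=(i,j)\in\mathbb Z^2$ put $|v|=i+j$, and let $e=e_1+e_2=(1,1)$. Let $\Gamma$ be a doubly infinite down-right lattice path that passes through the origin and lies in $\{|v|\ge0\}$. Two examples are the *corner*, formed by the nonnegative axes, and the *zigzag* $\{|v|\in\{0,1\}\}$.

To every site on or above $\Gamma$ we attach a real sequence $\lambda(v)=(\lambda_k(v))$. The row index $k$ runs over $\mathbb Z$ or over $\{1,2,\dots\}$; in the latter case $\lambda_0=+\infty$. The array *interlaces* if
$$\lambda_k(u)\le\lambda_k(v)\le\lambda_{k-1}(u)\qquad\text{whenever }v-u\in\{e_1,e_2\}.$$
The values on $\Gamma$ are the initial data, which we take to be deterministic.

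Let $\omega_k(v)$, $v\in\mathbb Z^2$, be i.i.d. weights. They are either geometric, with $\mathbb P(\omega=n)=(1-q)q^n$, or exponential with mean one. For $v$ strictly above $\Gamma$ set
$$m_k(v)=\max_{a=1,2}\lambda_k(v-e_a),\qquad M_k(v)=\min_{a=1,2}\lambda_{k-1}(v-e_a).$$
Interlacing gives $m_k(v)\le\lambda_{k-1}(v-e)\le M_k(v)$.

**Definition 1.** A *contact growth* is a random interlacing array such that, at all sites strictly above $\Gamma$,
$$\lambda_k(v)\le m_k(v)+\omega_k(v),$$
with equality whenever the right-hand side is at most $\lambda_{k-1}(v-e)$.

Thus a row follows the last passage recursion until it runs into the preceding row. What happens at a contact is otherwise arbitrary.

**Example 2.** For geometric weights and integer data, the *Schur rule* is
$$\lambda_k(v)=m_k(v)+\bigl(\omega_k(v)\bmod(M_k(v)-m_k(v)+1)\bigr),\tag{2}$$
with no reduction if $M_k(v)=\infty$. It samples the $\lambda_k(v)$ independently, with weights $q^{\lambda_k(v)}$ on $[m_k(v),M_k(v)]$. This is the Schur dynamics of [B, Example 8 and Theorem 10] with all parameters equal to $\sqrt q$.

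The *stopped rule*, defined for both kinds of weights, is
$$\lambda_k(v)=\min\{m_k(v)+\omega_k(v),\ \lambda_{k-1}(v-e)\}.\tag{3}$$
Both rules produce contact growths.

By a *corner growth* we mean one with $k\ge1$ and zero data on the corner. The next statement goes back to [B] for (2) and to [WW] for (3).

**Proposition 3.** *For geometric weights, the corner growths (2) and (3) have the same law along any down-right path joining the two axes. This law is the Schur process that gives each edge $uv$ of the path the weight $q^{||\lambda(u)|-|\lambda(v)||/2}$, where $|\lambda|=\sum_k\lambda_k$.*

*Proof.* Move the path across one square, replacing $v-e$ by $v$. By the skew Cauchy identity, the old and the new Schur process give the same law to the remaining partitions. Rule (2) then samples $\lambda(v)$ from the correct conditional law.

Given the remaining partitions, the numbers $\lambda_{k-1}(v-e)$ are independent, with weights $q^{-\lambda_{k-1}(v-e)}$ on $[m_k,M_k]$. Hence under (3), with $D=M_k-m_k$,
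$$\mathbb P(\lambda_k(v)\ge m_k+a)=q^a\,\frac{1-q^{D-a+1}}{1-q^{D+1}}=\frac{q^a-q^{D+1}}{1-q^{D+1}},\qquad 0\le a\le D.$$
This agrees with (2). ∎

For geometric weights put
$$c_1=\frac{2\sqrt q}{1-\sqrt q},\qquad c_2=\frac{q^{1/6}(1+\sqrt q)^{1/3}}{1-\sqrt q},\qquad c_3=\frac{(1+\sqrt q)^{2/3}}{q^{1/6}}.$$
For exponential weights put $(c_1,c_2,c_3)=(4,2^{4/3},2^{2/3})$.

In the stopped corner growth, $\lambda(n,n)$ is the Meixner ensemble or its $q\to1$ limit, the Laguerre ensemble. By the edge asymptotics of these ensembles [J1], for each $k$,
$$\text{the sequence }\ n^{-1/3}\bigl(\lambda_k(n,n)-c_1n\bigr)\ \text{ is tight.}\tag{4}$$

## 3. Example. Push-block particles and domino shuffling

In the model of [BF] with packed initial condition, let $a_k^j$ count the jumps made by particle $k$ of level $j$, $1\le k\le j$. Each counter increases at rate one. It is blocked so as to keep $a_k^j\le a_k^{j-1}$, and pushed so as to keep $a_k^j\ge a_{k-1}^{j-1}$.

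Let $\tau_k(a,j)$ be the time at which $a_k^j$ reaches $a$. Since the clocks have no memory,
$$\tau_k(a,j)=\min\bigl\{\max(\tau_k(a-1,j),\tau_k(a,j-1))+\omega,\ \tau_{k-1}(a,j-1)\bigr\}$$
with independent exponential $\omega$'s. Thus $\lambda_k(a+k-1,j)=\tau_k(a,j)$ is the stopped corner growth.

Now let time be discrete, let the levels be updated one after another, and let each jump be attempted with probability $1-q$. This is the Bernoulli case of [B, Example 8]. After a level-dependent shift of time it is domino shuffling [N], [BF]. The recursion now has geometric weights and contains $\tau_k(a-1,j)+1$ in place of $\tau_k(a-1,j)$. So $\tau_k(a,j)-a$ is again the stopped corner growth.

Theorem 6 below therefore applies to the jump times of both models.

## 4. Stacks of landscapes and the edge limit

For a path $\gamma$ on $[s,t]$, a starting height $a$, and a function $g$ on the plane (the *wall*), set
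$$V_k(\gamma;a,g)=\min\Bigl\{a+\mathcal L_k(\gamma),\ \inf_{s<r\le t}\bigl[g(\gamma_r)+\mathcal L_k(\gamma|_{[r,t]})\bigr]\Bigr\}.\tag{5}$$
This is the final height of a particle that starts at $a$, collects length along $\gamma$, and is reflected downward off $g$. Paths of length $-\infty$ have $V_k=-\infty$.

Let $f_1\ge f_2\ge\cdots$ be upper semicontinuous functions $\mathbb R\to[-\infty,\infty)$. Assume that none is identically $-\infty$ and that $f_1(x)\le C(1+|x|)$.

**Definition 4.** The *stack* with initial data $(f_k)$ is given by $h_0=+\infty$, $h_k(x,0)=f_k(x)$, and
$$h_k(p)=\sup_\gamma V_k\bigl(\gamma;f_k(\gamma(0)),h_{k-1}\bigr),\qquad t_p>0,\tag{6}$$
where $\gamma$ runs over the paths on $[0,t_p]$ that end at $p$.

The top row $h_1$ is the KPZ fixed point, and $h_k\le h_{k-1}$. The stack is monotone in its data, commutes with adding a constant to all rows, and inherits the symmetries of the landscape. As a supremum of a Borel functional over paths, $h_k(p)$ is a universally measurable function of the landscapes.

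**Proposition 5.** *Almost surely every $h_k$ is finite and continuous on $\mathbb R\times(0,\infty)$. The process $t\mapsto(h_k(\cdot,t))_{k\ge1}$ is Markov.*

For large $N$ we identify a site $v=(i,j)$ with a point of the plane, and rescale the array, by
$$x_v=\frac{i-j}{2c_3N^{2/3}},\qquad t_v=\frac{|v|}{2N},\qquad h^N_k(v)=\frac{\lambda_k(v)-c_1|v|/2}{c_2N^{1/3}}.\tag{7}$$
We write $h^N\Rightarrow h$ for convergence in distribution, jointly in $k$ and uniformly on compact subsets of $\mathbb R\times(0,\infty)$.

**Theorem 6.** *Consider any sequence of contact growths with rows $k\ge1$, started on paths $\Gamma_N$. Assume that $h_1^N(v)\le C(1+|x_v|)$ on $\Gamma_N$. Assume also that, for every $k$ and $x$:*

* *$\limsup h_k^N(v_N)\le f_k(x)$ for all sequences $v_N\in\Gamma_N$ with $x_{v_N}\to x$;*
* *$h_k^N(v_N)\to f_k(x)$ for at least one such sequence.*

*Then $h^N\Rightarrow h$, where $h$ is the stack with data $(f_k)$.*

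A corner growth satisfies these assumptions with $f_k(0)=0$ and $f_k=-\infty$ elsewhere. Call the corresponding stack the *droplet* and denote it by $\mathfrak h$.

**Corollary 7.** *For each $t>0$, the ensemble $\bigl(t^{-1/3}\mathfrak h_k(t^{2/3}\,\cdot\,,t)\bigr)_{k\ge1}$ is the parabolic Airy line ensemble.*

For instance, jointly with $\mathcal A_1(x)=\mathcal L_1(0,0;x,1)$, the second line can be realized as
$$\mathcal A_2(x)=\sup_{\gamma:\,(0,0)\to(x,1)}\ \inf_{0\le r\le1}\bigl[\mathcal L_1(\gamma_0;\gamma_r)+\mathcal L_2(\gamma|_{[r,1]})\bigr].$$

Another process with the same one-time laws comes from the RSK correspondence. Let $\hat h_1(p)+\dots+\hat h_k(p)$ be the maximal total length of $k$ paths from the origin to $p$ in one landscape, disjoint except at their endpoints. By [DZ, Corollary 1.9], $\hat h(\cdot,1)$ is also the parabolic Airy line ensemble. The top rows of $\hat h$ and $\mathfrak h$ even have the same space-time law.

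**Proposition 8.** *The processes $(\mathfrak h_1,\mathfrak h_2)$ and $(\hat h_1,\hat h_2)$ have different two-time distributions.*

Proposition 5 is proved in Section 6, and the other three statements in Section 8.

## 5. Two-sided stacks and the vicinal limit

Now let $k\in\mathbb Z$. Take functions $f_k\ge f_{k+1}$ such that, with $\ell(k,x)=C\log(2+|k|+|x|)$,
$$|f_k(x)+k|\le\ell(k,x),\qquad |f_k(x)-f_k(y)|\le\ell(k,x)|x-y|^{1/3}\quad\text{for }|x-y|\le1.\tag{8}$$
The basic example is the staircase $f_k\equiv-k$. Let $h^{(m)}$ be the stack formed by the rows $k\ge-m$, with no wall above row $-m$. It decreases as $m$ grows.

**Theorem 9.** *Almost surely, for each $k$ and each bounded subset of $\mathbb R\times[0,\infty)$, the function $h^{(m)}_k$ on that set does not depend on $m$ once $m$ is large. The limit $h$ satisfies (6) for all $k\in\mathbb Z$ and is a Markov process.*

We call $h$ the *two-sided stack*.

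**Theorem 10.** *Consider any sequence of contact growths with rows $k\in\mathbb Z$, started on the zigzag. Assume that, on the zigzag, $|h_k^N(v)+k|\le\ell(k,x_v)$ and $h^N_k\to f_k$ locally uniformly for each $k$. Then $h^N\Rightarrow h$, where $h$ is the two-sided stack.*

**Theorem 11.** *There is a constant $C'$, depending only on the constant in (8), such that the two-sided stack satisfies*
$$\lim_{t\to\infty}\mathbb P\Bigl(\bigl|h_0(0,t)+\tfrac{\pi^2}{3}\,t\bigr|\le C'\log t\Bigr)=1.$$

These three theorems are proved in Section 9.

**Remark 12.** By scaling and shear invariance, the staircase $f_k(x)=-ak+bx$ moves with speed $b^2/4-\pi^2/(3a^2)$. View the rows as level lines of a surface $\mathsf H(x,y,t)$, so that $\mathsf H=k$ on the curve $y=h_k(x,t)$. The speed of this surface as a function of its slope is
$$\mathsf H_t=\frac{\mathsf H_x^2}{4|\mathsf H_y|}-\frac{\pi^2}{3}|\mathsf H_y|^3.$$
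The Hessian of the right-hand side has determinant $-\pi^2$ at every slope. A negative determinant is the defining property of the anisotropic KPZ class.

## 6. General properties of stacks

For $s<r<t$, formula (5) gives
$$V_k(\gamma;a,g)=V_k\bigl(\gamma|_{[r,t]};\,V_k(\gamma|_{[s,r]};a,g),\,g\bigr).$$
Since $V_k$ is monotone and continuous in $a$, a stack can be restarted at any time $s<t_p$:
$$h_k(p)=\sup_\gamma V_k\bigl(\gamma;h_k(\gamma_s),h_{k-1}\bigr)\le\sup_{o:\,t_o=s}\bigl[h_k(o)+\mathcal L_k(o;p)\bigr].\tag{9}$$
Here $\gamma$ runs over the paths on $[s,t_p]$ that end at $p$. The next lemma gives a bound in the other direction.

**Lemma 13.** *Let $0\le t_o<t_p$, and let $k$ be the $n$-th row from the top of a stack. Suppose that $|\mathcal L_i+E|\le\eta$ for these $n$ rows and all pairs of points in the box $[-R,R]\times[t_o,t_p]$, where*
$$R>|x_o|+|x_p-x_o|+(3n\eta(t_p-t_o))^{1/2}.$$
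*Then*
$$h_k(p)\ge\min_{0\le j<n}\bigl[h_{k-j}(o)-(2j+1)\eta\bigr]-E(o;p).\tag{10}$$

*Proof.* In (9) take an $\mathcal L_k$-geodesic from $o$ to $p$. For a point $z$ of this geodesic lying in the box,
$$\mathcal L_k(z;p)=\mathcal L_k(o;p)-\mathcal L_k(o;z)\ge E(o;z)-E(o;p)-2\eta.$$
In particular $E(o;z)\le E(o;p)+3\eta$, so the geodesic never reaches the sides of the box. Therefore
$$h_k(p)+E(o;p)\ge\min\Bigl\{h_k(o)-\eta,\ \inf_z\bigl[h_{k-1}(z)+E(o;z)\bigr]-2\eta\Bigr\}.$$
Repeat the argument with $z$ and row $k-1$, and so on. All points that occur satisfy $E(o;z)\le E(o;p)+3n\eta$, so they have $|x_z|<R$. ∎

*Proof of Proposition 5.* The rows are ordered, so (1) and Lemma 13 give
$$h_k(p)\ge h_k(o)-E(o;p)-C(t_p-t_o)^{1/4},\tag{11}$$
where the random constant $C$ is uniform for $o,p$ in a bounded set. Taking $t_o=0$ shows that $h_k$ is locally bounded below at positive times. By (1), $h_k(x,t)\le C(1+|x|)$ on bounded time intervals.

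Hence, for $p$ near a given point and $s$ close to $t_p$, the supremum over $o$ in (9) can be restricted to a bounded set. By (9) and (11), $h_k(p)$ then differs by at most $C(t_p-s)^{1/4}$ from $\sup_{t_o=s}[h_k(o)-E(o;p)]$. The latter is continuous in $p$, so $h_k$ has zero oscillation at the given point.

The Markov property follows from (9) and the independence of the landscapes on disjoint time intervals. ∎

We now show that distant rows are screened off. Take data as in (8). Let $\alpha>0$ be a small absolute constant and put $A=m^{2\alpha}$. Let $\mathcal G_m$ be the event that
$$|\mathcal L_k(o;p)+E(o;p)|\le A\Bigl(1+\frac{|x_o|+|x_p|}{m^3}\Bigr)(t_p-t_o)^{1/4}\tag{12}$$
for $-m\le k\le0$ and $0\le t_o<t_p\le m^\alpha$. By (1), almost surely $\mathcal G_m$ holds for all large $m$.

**Proposition 14.** *Let $m$ be large, let $T\le m^\alpha$, and assume $\mathcal G_m$. Let $w_{-m},\dots,w_0$ be functions on $[-m^2,m^2]\times(0,T]$ such that $w_{-m}\ge0.8\,m$ and*
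$$w_k(\gamma_t)\ge V_k\bigl(\gamma;f_k(\gamma(0)),w_{k-1}\bigr),\qquad -m<k\le0,$$
*for all paths $\gamma:[0,t]\to[-m^2,m^2]$ with $0<t\le T$. Then $w_0\ge h_0^{(m)}$ on $[-m,m]\times(0,T]$.*

The idea is that a discrepancy in row $0$ must be passed down from row $-m$ through a chain of $m$ contacts, and the rows cannot move fast enough to form such a chain.

*Proof.* Write $g=h^{(m)}$. All rows below lie in $[-m,0]$ and all times lie in $[0,T]$. The symbol $O^*(X)$ denotes a quantity bounded by $A^CX$ with an absolute constant $C$. We choose $\alpha$ so small that each such factor $A^C$ is at most $m^{1/100}$.

*Step 1: the rows stay in place.* By (8), (9) and (12),
$$g_k(x,t)+k\le O^*(1+|x|/m^3)\qquad\text{for all }x.$$
For a lower bound, apply Lemma 13 with $R=m^3$, $x_o=x_p=x$, $|x|\le2m^2$, and $t_p-t_o\le(6A)^{-4}$. We may take $\eta=1/2$. The lemma shows that $\min_k[g_k(x,t)+k]$ drops by at most $1/2$ during such a time step. There are $O^*(1)$ steps, so
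$$|g_k(x,t)+k|\le B\quad\text{for }|x|\le2m^2,\qquad\text{where }B=O^*(1).\tag{13}$$

In this region $g_{k-j}-g_k\ge(j-2B)_+$. Also $(j-2B)_+-(2j+1)\eta\ge-(4B+1)\eta$ when $\eta\le1/2$. A second application of Lemma 13 therefore gives
$$g_k(p)\ge g_k(o)-E(o;p)-O^*\bigl((t_p-t_o)^{1/4}\bigr)\tag{14}$$
for $o,p$ in the region with $0<t_p-t_o\le(6A)^{-4}$.

*Step 2: nearly optimal paths move slowly.* Let $|x_p|\le m^2$, and suppose that $g_k(p)\le g_k(z)+\mathcal L_k(z;p)+1$. Step 1 and (12) give $E(z;p)=O^*(1+|x_z|/m^3)$. Since $|x_z|\le m^2+(T\,E(z;p))^{1/2}$, we get $E(z;p)=O^*(1)$, that is,
$$|x_z-x_p|=O^*\bigl((t_p-t_z)^{1/2}\bigr).\tag{15}$$

*Step 3: a modulus of continuity.* Put $\tau=m^{-1/5}$. We claim that
$$g_k(z)-g_k(p)\le\tfrac12\tag{16}$$
if $|x_z|,|x_p|\le m^2$, $|x_z-x_p|\le\tau$, $t_z>0$ and $0\le t_p-t_z\le m^{-1/2}$.

By (9), there is a point $o$ at time $(t_z-\tau)_+$ with $g_k(z)\le g_k(o)+\mathcal L_k(o;z)+\frac1{10}$. By (15), $|x_o-x_z|=O^*(\tau^{1/2})$. If $t_z\ge\tau$, then (12) and (14) give
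$$g_k(z)-g_k(p)\le\tfrac1{10}+\frac{(x_p-x_o)^2-(x_z-x_o)^2}{\tau}+O^*(\tau^{1/4})=\tfrac1{10}+O^*(\tau^{1/4}).$$
If $t_z<\tau$, apply (14) from $(x_p,0)$ to $p$ and use (8). This gives
$$g_k(z)-g_k(p)\le\tfrac1{10}+f_k(x_o)-f_k(x_p)+O^*(\tau^{1/4})=\tfrac1{10}+O^*(\tau^{1/6}).$$
In both cases (16) follows.

*Step 4: the chain of contacts.* Suppose that $w_k(p)<a\le g_k(p)$, with $k>-m$ and $|x_p|\le m^2/2$. Choose $\beta\in(0,1)$ with $w_k(p)<a-\beta$. Choose a path $\gamma$ in (6) whose value exceeds $g_k(p)-\beta$. By the concatenation rule for $V_k$,
$$g_k(\gamma_r)+\mathcal L_k(\gamma|_{[r,t_p]})>g_k(p)-\beta\qquad\text{for all }r\in[0,t_p].\tag{17}$$
So (15) holds for all points of $\gamma$, and $\gamma$ stays in $[-m^2,m^2]$.

Apply the hypothesis on $w$ to $\gamma$. By (17) with $r=0$, the first term of the minimum (5) exceeds $a-\beta$. Hence some point $z=\gamma_r$ with $r>0$ satisfies
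$$w_{k-1}(z)+\mathcal L_k(\gamma|_{[r,t_p]})<a-\beta.$$
Subtracting (17), we obtain
$$w_{k-1}(z)<a'\le g_{k-1}(z),\qquad\text{where }a'=a+g_k(z)-g_k(p).$$
This is the situation we started from, one row higher.

Now assume that $w_0(p_0)<g_0(p_0)$ with $|x_{p_0}|\le m$, and put $a_0=g_0(p_0)\le B$. Iterating $m$ times produces points $p_1,\dots,p_m$ with nonincreasing times, and numbers $a_1,\dots,a_m$. By (15) the total displacement is $O^*(m)$, so every iteration is legitimate.

At most $Tm^{1/2}$ steps last longer than $m^{-1/2}$. By (13), each of them increases $a_i$ by at most $2B$. By (15) and (16), every other step increases $a_i$ by at most $1/2$. Thus
$$0.8\,m\le w_{-m}(p_m)<a_m\le B+2BTm^{1/2}+m/2,$$
which is false for large $m$. ∎

## 7. General limits of contact growth

The *weight* of an up-right lattice path in row $k$ is the sum of $\omega_k(u)-c_1/2$ over its sites $u$ other than the first. For $u\le v$ let $G_k(u;v)$ be the maximal weight of a path from $u$ to $v$. Put $d_k^N=G_k/(c_2N^{1/3})$.

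We use two known results. First, in the coordinates (7), $d_k^N$ converges in distribution to $\mathcal L_k$, uniformly on compact sets [DV, Theorem 1.7]. Second, let $c_0=\sqrt q/(1-q)$ for geometric weights and $c_0=1$ for exponential weights. Then
$$\frac{G_k(0;(i,j))+c_0(\sqrt i-\sqrt j)^2}{(i+j)^{1/3}}\quad\text{has bounded moments of every order,}\tag{18}$$
uniformly for $1/10\le i/j\le10$. This follows from the tail bounds of [J1], [BDMMZ] and [LR]; see also [CLW, Section 2.1].

**Lemma 15.** *Fix $T\ge1$. There are $c>0$ and a tight sequence $\Lambda_N$ with the following property. Put $\Lambda(k,v)=\Lambda_N(2+|k|+|x_v|)^{1/100}$. For all $k$ and all sites $u\le v$ with $|t_v|\le T$,*
$$d_k^N(u;v)\le\Lambda(k,v)\,\delta^{1/4}-c\,\frac{(x_u-x_v)^2}{\delta}\qquad\text{if }\ \max(t_v-t_u,1/N)\le\delta\le T,\tag{19}$$
$$d_k^N(v-ne;v)\ge-\Lambda(k,v)\,(n/N)^{1/4}\qquad\text{if }\ n=20\cdot2^l\le N,\ l\ge0.\tag{20}$$

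*Proof.* For $n$ a power of two, let the *cell* $Q(z,n)$ consist of the sites whose coordinates $i+j$ and $i-j$ differ from those of the site $z$ by at most $n$ and $n^{2/3}$, respectively. We claim that
$$n^{-1/3}\max_{u\in Q(z,n)}\bigl(-G(z-10ne;u)\bigr)_+$$
has bounded moments of every order. By symmetry, the same then holds for $G(u;z+10ne)$.

Cover the cell by $O(4^l)$ cells of size $n_l=2^{-l}n$, for each $l$ with $n_l\ge1$. Given $u$, choose centres $z_l$ with $z_0=z$ and $u\in Q(z_l,n_l)$. Join the points $z_l-10n_le$ consecutively. The $l$-th increment has both coordinates in $[3n_l,7n_l]$, and they differ by $O(n_l^{2/3})$. There are $O(16^l)$ possible $l$-th steps. By (18), the worst loss among them has $L^b$-norm $O(16^{l/b}n_l^{1/3})$, which is summable over $l$ for $b>12$. The final step to $u$ has bounded length and loses $O(1)$. Superadditivity of $G$ proves the claim.

For $v\in Q(z,n)$, passing through $z-10ne$ now bounds $G(v-20ne;v)$ from below.

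For the upper bound, let $v\in Q(z,n)$, $u\le v$ and $|v|-|u|\le n$. Then $u\in Q(z_a,2n)$ for some integer $a$, where $z_a$ is $z$ with $i-j$ shifted by about $an^{2/3}$. We have
$$G(u;v)\le G(z_a-20ne;z+10ne)-G(z_a-20ne;u)-G(v;z+10ne).$$
By (18), the claim, and a union bound over $a$, this is at most $n^{1/3}(Y-ca^2)$. Here $Y$ depends only on the cell $Q(z,n)$ and has bounded moments of every order.

At scale $\delta\asymp n/N$ there are $O(\delta^{-5/3})$ cells per unit of $x$. Replacing $\delta^{1/3}$ by $\delta^{1/4}$ leaves a factor $\delta^{1/12}$ to spare. A union bound over cells, dyadic scales and rows, with a moment of high order, completes the proof. ∎

From now on we fix $T$ and work at times less than $T$. It suffices to prove convergence along a further subsequence of any given subsequence. By Skorokhod's representation theorem we may assume that, almost surely, $d_k^N\to\mathcal L_k$ locally uniformly for all $k$, and $\Lambda_N$ is bounded. By the Borel–Cantelli lemma, for large $N$ all $\omega_k(i,j)$ with $|k|,|i|,|j|\le N^4$ are at most $\log^2N$.

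Definition 1 and the inequality $\lambda_k(v)\ge m_k(v)$ imply
$$\lambda_k(v)\ge\min\{m_k(v)+\omega_k(v),\ \lambda_{k-1}(v-e)-\omega_k(v)\}.\tag{21}$$
For an up-right path $\pi=(u_0,\dots,u_n)$ in row $k$, let $\pi[u]$ be the weight of its part from $u$ onward, divided by $c_2N^{1/3}$. If $u_1,\dots,u_n$ are strictly above $\Gamma$, iterating (21) gives
$$h^N_k(u_n)\ge\min\Bigl\{h_k^N(u_0)+\pi[u_0],\ \min_{i\ge1}\bigl(h^N_{k-1}(u_i-e)+\pi[u_i]\bigr)\Bigr\}-o(1).\tag{22}$$
The error is $O(N^{-1/3}\log^2N)$, uniformly over all paths used below.

Let $\overline h_k(p)$ and $\underline h_k(p)$ be the largest and the smallest limit point of $h^N_k(v_N)$ over all sequences of sites $v_N\to p$. They are upper and lower semicontinuous, respectively. If both equal a continuous function, then $h^N_k$ converges to it locally uniformly.

**Proposition 16.** (i) *Under the assumptions of Theorem 6 or Theorem 10, for $t_p>0$,*
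$$\overline h_k(p)\le\sup_\gamma V_k\bigl(\gamma;f_k(\gamma(0)),\overline h_{k-1}\bigr),$$
*where $\gamma$ is as in (6).*

(ii) *Let $\gamma$ be a path on $[s,t]$ with $s>0$. Suppose that $\underline h_{k-1}(\gamma_s)\ge a$, and that $\liminf h_k^N(u_N)\ge a$ for some sites $u_N\to\gamma_s$. Then $\underline h_k(\gamma_t)\ge V_k(\gamma;a,\underline h_{k-1})$.*

*Proof.* (i) Let $v_N\to p$ and $h_k^N(v_N)\to b>-\infty$ along a subsequence. Trace back from $v_N$ to $\Gamma_N$, always moving to a site that attains the maximum $m_k$. By Definition 1, every site $u$ of the resulting path $\pi_N$ satisfies
$$h_k^N(v_N)\le h^N_k(u)+\pi_N[u]\le h^N_{k-1}(u)+\pi_N[u].\tag{23}$$

Take $u$ to be the first site. By (19) and the linear bound on the data, $x_u$ is bounded and the rescaled weight of $\pi_N$ is bounded below. Also $t_u\to0$, because $i+j\le|i-j|$ on $\Gamma_N$.

By (19), the paths $\pi_N$ stay in a bounded set, and their subpaths have rescaled weights bounded above. Hence these weights are also bounded below. Applying (19) once more gives
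$$(x_u-x_{u'})^2\le C\max(|t_u-t_{u'}|,1/N)\qquad\text{for }u,u'\in\pi_N.$$
So a subsequence of the $\pi_N$ converges uniformly to a path $\gamma$ on $[0,t_p]$.

If $u_N\in\pi_N$ and $u_N\to\gamma_r$, then $\limsup\pi_N[u_N]\le\mathcal L_k(\gamma|_{[r,t_p]})$. To see this, bound the weight by the sum of $d_k^N$ over a fixed partition; for $r=t_p$ use (19). Passing to the limit in (23) gives $b\le V_k(\gamma;f_k(\gamma(0)),\overline h_{k-1})$.

(ii) Take a real number $b<V_k(\gamma;a,\underline h_{k-1})$ and put $\varphi(r)=\mathcal L_k(\gamma|_{[r,t]})$. The function $\varphi$ is continuous, and $\underline h_{k-1}(\gamma_r)>b-\varphi(r)$ on $[s,t]$. By compactness there is $\rho>0$ such that, for large $N$,
$$h_{k-1}^N(u)>b-\varphi(r)\qquad\text{whenever }u\text{ is within }\rho\text{ of }\gamma_r.$$

Take a partition $(r_i)$ of $[s,t]$ of small mesh $\delta$, and sites $z_i\to\gamma_{r_i}$. The first of these is $u_N$, and the last is an arbitrary sequence tending to $\gamma_t$. Join them by lattice geodesics into a path $\pi$.

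The rescaled weight of the $i$-th piece tends to
$$\mathcal L_k(\gamma_{r_i};\gamma_{r_{i+1}})\ge\varphi(r_i)-\varphi(r_{i+1})\ge-1.$$
By (19), every site $u$ of this piece is within $C\delta^{1/2}<\rho/2$ of $\gamma_{r_i}$, and $d_k^N(z_i;u)\le C\delta^{1/4}$. Hence
$$\pi[u]\ge\varphi(r_i)-C\delta^{1/4}-o(1).$$
Now (22) gives $\underline h_k(\gamma_t)\ge b-C\delta^{1/4}$. Let $\delta\to0$. ∎

## 8. Application to the edge

*Proof of Theorem 6.* Proposition 16(i) and induction on $k$ give $\overline h_k\le h_k$. For the lower bound we must first rule out a loss of height during the initial $o(N)$ steps, when the rows may be in constant contact.

Choose a countable set $Y_k$ such that the points $(y,f_k(y))$, $y\in Y_k$, are dense in the finite part of the graph of $f_k$. For $y\in Y_k$ choose $u_N\in\Gamma_N$ with $x_{u_N}\to y$ and $h^N_k(u_N)\to f_k(y)$. Let $\tilde\lambda$ be the stopped corner growth driven by the weights in the quadrant with apex $u_N$. Then
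$$\lambda_j(u_N+v)\ge\lambda_k(u_N)+\tilde\lambda_j(v)-j\log^2N,\qquad j\le k,\quad v\in[0,N]^2.$$
On the axes this follows from interlacing, and inside the square it follows from (21) by induction.

For $s\in\{1/2,1/3,\dots\}$ take $v=\lfloor sN\rfloor e$. By (4), the variables $(\tilde\lambda_k(v)-c_1|v|/2)/(c_2N^{1/3})$ are tight. We include this countable family in the Skorokhod coupling and denote the limits by $X_{k,y,s}$. Thus
$$\liminf_N h_k^N\bigl(u_N+\lfloor sN\rfloor e\bigr)\ge f_k(y)+X_{k,y,s}.\tag{24}$$
By (4) again, $X_{k,y,s}\to0$ in probability as $s\to0$. So it tends to zero almost surely along some sequence of $s$.

Assume inductively that $\underline h_{k-1}=h_{k-1}$ at positive times. Let $\gamma$ be a path in (6) with finite value. Take $0<s<s'<t_p$ and $y\in Y_k$ close to $\gamma(0)$. Replace $\gamma|_{[0,s']}$ by an $\mathcal L_k$-geodesic $\gamma'$ from $o=(y,s)$ to $\gamma_{s'}$.

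For $z$ on $\gamma'$, apply (11) to row $k-1$ from the point $(y,0)$. Since $f_{k-1}\ge f_k$ and $E((y,0);z)\le E(o;z)$, this and (1) give
$$h_{k-1}(z)\ge f_k(y)+\mathcal L_k(o;z)-Cs'^{1/4},$$
with $C$ independent of $y,s,s'$. So a particle that starts at height
$$a=f_k(y)-|X_{k,y,s}|-Cs'^{1/4}$$
is never pushed by the wall along $\gamma'$. By (24) and Proposition 16(ii),
$$\underline h_k(p)\ge V_k\bigl(\gamma|_{[s',t_p]};\ a+\mathcal L_k(o;\gamma_{s'}),\ h_{k-1}\bigr).$$

Let $s\to0$ along the sequence chosen above. Then let $(y,f_k(y))\to(\gamma(0),f_k(\gamma(0)))$. The starting height on the right tends to a limit that is at least $f_k(\gamma(0))+\mathcal L_k(\gamma|_{[0,s']})-Cs'^{1/4}$. Hence
$$\underline h_k(p)\ge V_k\bigl(\gamma;f_k(\gamma(0)),h_{k-1}\bigr)-Cs'^{1/4}.$$
Let $s'\to0$ and take the supremum over $\gamma$. We obtain $\underline h_k=\overline h_k=h_k$. ∎

*Proof of Corollary 7.* Apply Theorem 6 to the corner growth (2), and restrict to the sites $(i,N)$. For bounded $x_v$ they have $t_v\to1$, so the limit is $\mathfrak h(\cdot,1)$.

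By Proposition 3, the partitions $\lambda(i,N)$ form the Schur process of nonintersecting geometric walks. Its edge limit is the parabolic Airy line ensemble [DNV]. This settles the case $t=1$, and the general case follows by scale invariance. ∎

*Proof of Proposition 8.* Let $P(y)=\hat h_1(y,1)$. Let $P(y,y')$ be the maximal total length of two disjoint paths from the origin to $(y,1)$ and $(y',1)$.

Replacing two paths by their pointwise minimum and maximum does not decrease their total length. This follows by applying the quadrangle inequality for $\mathcal L$ [DOV] on each interval of a partition. Performing this operation on a single path and the appropriate member of a disjoint pair gives
$$P(-1,1)+P(0)\ge P(0,1)+P(-1),\qquad P(0,1)+P(0)\ge P(0,0)+P(1).$$
Adding these, we get
$$P(-1,1)\ge P(-1)+P(1)-P(0)+\hat h_2(0,1).$$

Let $F_M$ be the event that the ensemble at time one satisfies
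$$\mathcal A_1(\pm1)\ge M,\quad\sup\mathcal A_1\le M+1,\quad\mathcal A_1(0)\le C,\quad\mathcal A_2(0)\ge-C,\quad\sup\mathcal A_2\le C.$$
For a large fixed $C$ it has positive probability for every $M>C$, by the Brownian Gibbs property of $\mathcal A_1$ on $[-2,2]$.

On $F_M$ we have
$$\hat h_1(0,2)+\hat h_2(0,2)\ge2M-2C+Z,\qquad\hat h_1(0,2)\le M+1+Z'.$$
Here $Z$ is the two-path value from $(\pm1,1)$ to $(0,2)$, and $Z'=\sup_y\mathcal L(y,1;0,2)$. Both are finite [DZ] and independent of $F_M$. Hence $\mathbb P(\hat h_2(0,2)>M/2\mid F_M)\to1$ as $M\to\infty$.

For the droplet, (9) gives $\mathfrak h_2(0,2)\le C+\sup_y\mathcal L_2(y,1;0,2)$ on $F_M$. So the same conditional probability tends to $0$. ∎

## 9. Application to the two-sided stacks

The assumptions of Section 5 are preserved, with a new constant, by the shift $f_k\mapsto f_{k+1}+1$ and by its inverse. So it is enough to prove stabilization and convergence for row $0$.

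*Proof of Theorem 9.* Apply Proposition 14 with $w=h^{(2m)}$. The bound $w_{-m}\ge0.8\,m$ follows from (13) with $2m$ in place of $m$. Together with monotonicity in $m$, this shows that almost surely, for all large $m$,
$$h_0^{(m)}=h_0^{(2m)}=h_0^{(4m)}=\dots=h_0\qquad\text{on }[-m,m]\times[0,m^\alpha].\tag{25}$$

By (1), the paths to $p$ with $f_k(\gamma(0))+\mathcal L_k(\gamma)\ge h_k(p)-1$ lie in a bounded set. On this set $h_{k-1}^{(m)}=h_{k-1}$ for large $m$. Hence (6), and with it (9), passes to the limit.

Finally, restart the rows $k\ge-m$ at time $s$ from $h(\cdot,s)$, with no wall on top. The result lies between $h$ and $h^{(m)}$, so it converges to $h$. Thus the future of $h$ is a function of $h(\cdot,s)$ and of the landscapes after time $s$. This is the Markov property. ∎

*Proof of Theorem 10.* Proposition 16(i) gives $\overline h_k\le h_k^{(m)}$ for every $m\ge-k$, hence $\overline h_0\le h_0$. For the lower bound we check that $w=\underline h$ satisfies the hypotheses of Proposition 14.

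*A bound for one time step.* Let $v$ be strictly above $\Gamma$. Take $n=20\cdot2^l\le N$, put $\delta=n/N$, and suppose that $\theta=\Lambda(k,v)\delta^{1/4}\le c/10$. Let $u$ lie on a lattice geodesic from $v-ne$ to $v$ in row $k$, and put $\zeta=|x_u-x_v|$.

By (19) and (20), $c\zeta^2/\delta\le\theta(3+\zeta)$. Hence $\zeta\le\delta^{1/2}$, and then $d^N_k(u;v)\ge-3\theta$. Apply (22) to the part of this geodesic after its last visit to $\Gamma$, or to all of it if there is no such visit. We get
$$h_k^N(v)\ge\min\Bigl\{h^N_k(u_0),\ \min_uh^N_{k-1}(u)\Bigr\}-3\theta-o(1).\tag{26}$$
Here $u_0$ and $u$ are sites on or above $\Gamma$, not later than $v$, and within $\delta^{1/2}$ of $v$ in the $x$ coordinate. Moreover, either $u_0=v-ne$ or $u_0\in\Gamma$.

*Distant rows stay high.* We claim that there is $M_0$ such that, for large $N$ and all powers of two $M\in[M_0,2N]$,
$$h^N_{-M}(v)\ge0.8\,M\qquad\text{for }|x_v|\le M^2,\ t_v\le T.\tag{27}$$
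For $M>N$ this is immediate. Indeed, $\lambda_k$ is nondecreasing in the direction $e$, so $h_k^N$ loses only $O(N^{2/3})$.

To pass from $2M$ to $M$, choose $\delta\asymp M^{-1/2}$. For $|k|\le2M$ and $|x_v|\le4M^2$ we have $\theta=O(M^{1/50-1/8})$. So the loss in (26) is at most $1/2$ when $M_0$ and $N$ are large. We show that
$$h^N_{-M-j}(v)\ge0.9\,M+\frac j2-\frac{t_v}{\delta}\qquad\text{for }0\le j\le M,\ |x_v|\le M^2+j.$$

For $j=M$ this follows from (27) for $2M$. On $\Gamma$ it holds with room to spare, by the assumption on the data. The remaining cases follow from (26), by induction downward in $j$ and upward in time. The term with row $k-1$ has a margin of $1/2$, and the term with $v-ne$ has a margin of $1$. Taking $j=0$ proves (27), since $T/\delta=O(M^{1/2})$.

*The initial data are attained.* Use (26) with $v\to(x,0)$ and with $\delta>t_v$ tending to zero. Then $u_0\in\Gamma$, and we obtain
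$$\underline h_k(x,0)\ge\min\{f_k(x),\underline h_{k-1}(x,0)\}.$$
Iterate this up to row $-M$, use (27), and let $M\to\infty$. This gives $\underline h_k(x,0)\ge f_k(x)$.

*Conclusion.* Let $\gamma$ be a path of finite length on $[0,t]$. Apply Proposition 16(ii) to $\gamma|_{[s,t]}$ with $a=\underline h_k(\gamma_s)$, and let $s\to0$. Lower semicontinuity of $\underline h_k$ and continuity of length give
$$\underline h_k(\gamma_t)\ge V_k\bigl(\gamma;f_k(\gamma(0)),\underline h_{k-1}\bigr).$$
By (27), $\underline h_{-M}\ge0.8\,M$ for $|x|<M^2$, and the proof of Proposition 14 uses this bound only in the interior of the window. We conclude that $\underline h_0\ge h_0^{(M)}\ge h_0$ for $|x|\le M$ and $0<t<T$, for all large powers of two $M$. ∎

*Proof of Theorem 11.* We compare the two-sided stack with a window deep inside the droplet. Put
$$H(n,s)=-s^{1/3}(3\pi n/2)^{2/3}.$$
For large $t$ let
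$$m=\lceil t^{1/\alpha}\rceil,\qquad K=m^5,\qquad S=\frac{3K}{2\pi^2}.$$
At the point $(K,S)$ we have
$$H=-\tfrac32K,\qquad\partial_nH=-1,\qquad\partial_sH=-\tfrac{\pi^2}{3},\tag{28}$$
and the second derivatives of $H$ nearby are $O(1/K)$.

The number of Airy points above $-y$ has mean $\frac{2}{3\pi}y^{3/2}+O(1)$ and variance $O(\log y)$ [S]. It is distributed as a sum of independent Bernoulli variables [HKPV]. By Bernstein's inequality and Corollary 7, for a sufficiently large $C$ the bound
$$\bigl|\mathfrak h_n(x,s)+x^2/s-H(n,s)\bigr|\le C\log K\tag{29}$$
fails with probability at most $K^{-1000}$, for each fixed $x$, $n\in[K-m,K]$ and $s\in[S-1,S+m]$.

So with probability tending to one, (29) holds for all these $n$ on a grid of mesh $K^{-100}$ covering $|x|\le K^2+1$ and these times. Every point with $|x|\le K^2$ and $S\le s\le S+t$ has a grid point before it and a grid point after it, each at time distance between $K^{-100}$ and $2K^{-100}$ and at spatial distance at most $K^{-100}$. Apply Lemma 13 to these two pairs. There are at most $K$ rows, so by (1) the losses are $o(1)$. Thus (29) holds throughout this region, with a larger $C$.

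For $|x|>K^2$, (1) gives $\mathfrak h_n(x,S)\le\mathfrak h_1(x,S)\le-x^2/(2S)$, again with probability tending to one.

Set
$$W_k(x,r)=\mathfrak h_{K+k}(x,S+r)+\tfrac32K,\qquad -m\le k\le0.$$
By (8), (28) and the preceding bounds, there is a deterministic $D=O(\log t)$ such that, with probability tending to one:

* $W_k(x,0)\le f_k(x)+D$ for all $x$;
* $W_k(x,0)\ge f_k(x)-D$ for $|x|\le m^2$;
* $|W_k(x,r)+k+\pi^2r/3|\le D$ for $|x|\le m^2$ and $0\le r\le t$.

Let $g$ be the stack with data $(f_k)_{k\ge-m}$, driven by the landscapes $\mathcal L_{K+k}$ shifted in time by $S$. It has the law of $h^{(m)}$, and its event $\mathcal G_m$ has probability tending to one.

The first property, (9) and monotonicity give $W_0\le g_0+D$. The other two properties and (9) show that $w=W+D$ satisfies the hypotheses of Proposition 14. Hence $g_0(0,t)\le W_0(0,t)+D$. Therefore
$$\bigl|g_0(0,t)+\tfrac{\pi^2}{3}t\bigr|\le2D$$
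with probability tending to one. Finally, by (25), $h_0^{(m)}(0,t)=h_0(0,t)$ with probability tending to one. ∎
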